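\documentclass[11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[most]{tcolorbox}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\K}{\mathcal K}
\newcommand{\X}{\mathsf X}
\newcommand{\n}{\mathbf n}
\newcommand{\dv}{\operatorname{div}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{defin}{Definition}[section]
\newtheorem{rmk}{Remark}[section]
\newtheorem{example}{Example}[section]

\begin{document}
\title{\Large\bf Ma\~n\'e's Conjecture on the Two-Torus\\ in the Smooth Topology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Ma\~n\'e's conjecture on $\T^2=\R^2/\Z^2$ in the $C^\infty$ topology. Given a smooth Tonelli Hamiltonian $H$ and a cohomology class $P$, the Aubry set of $H+V$ at $P$ is one hyperbolic periodic orbit or one hyperbolic equilibrium for an open and dense set of $V\in C^\infty(\T^2)$. This was known in the $C^2$ topology.

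In terms of the effective Hamiltonian, a prescribed point $P$ generically lies inside the minimal level set or inside a flat edge of its level curve. The main step shows that, near a minimal set without closed orbits, a potential that is small in $C^r$ can imitate a change of the class $P$, although the set is only Lipschitz.
\end{abstract}

\section{Introduction}

Let $H=H(p,x)$ be a convex Hamiltonian on $\R^2\times\T^2$ and let $V=V(x)$ be a periodic potential. As $\epsilon\to0$, the equation
\[
U_t+H\left(DU,\frac x\epsilon\right)+V\left(\frac x\epsilon\right)=0
\]
homogenizes to $U_t+\overline H_V(DU)=0$ \cite{LPV}. The value $\overline H_V(P)$ of the effective Hamiltonian is the only constant for which the cell problem
\begin{equation}\label{cell}
H(P+Du,x)+V(x)=\overline H_V(P)
\end{equation}
has a periodic viscosity solution. It is convex in $P$, and by \cite{CIPP}
\begin{equation}\label{infmax}
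\overline H_V(P)=\inf_{w\in C^1(\T^2)}\ \max_{x\in\T^2}\ \bigl(H(P+Dw,x)+V(x)\bigr).
\end{equation}
We write $\overline H$ when $V=0$.

To each $P$ belongs a compact invariant set of action-minimizing orbits, the Aubry set. It may be a closed orbit, an invariant torus, or a lamination with Cantor cross-section. Ma\~n\'e \cite{Ma} conjectured, for every closed manifold, that only the first possibility survives the addition of a generic smooth potential. The class $P$ is fixed in advance, and only $V$ may be varied.

\medskip
\noindent\textbf{$\bullet$ Known results.}

\medskip
{\bf $\star$ \underline{Fixed class, any dimension}.}
\begin{itemize}
\item For generic $V$ the minimizing measure is unique \cite{Ma}. A minimizing closed orbit can be made hyperbolic by a $C^\infty$-small potential, and then it persists \cite{CI}. So the issue is to create a closed orbit.
\item Figalli and Rifford \cite{FR} created one with potentials that are small in $C^1$, and small in $C^2$ under additional regularity assumptions on a subsolution of \eqref{cell}.
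\end{itemize}

{\bf $\star$ \underline{Fixed class, two dimensions}.}
\begin{itemize}
\item Contreras, Figalli and Rifford \cite{CFR} proved that Aubry sets on surfaces are $C^2$-generically hyperbolic. Building on this, Contreras \cite{C} proved the conjecture on surfaces in the $C^2$ topology.
\end{itemize}

{\bf $\star$ \underline{Varying class, two dimensions}.}
\begin{itemize}
\item On $\T^2$, flat edges of the level curves of $\overline H$ above the minimum have rational normals. They correspond to gaps between periodic minimizers \cite{B,M1}. See \cite{KS,SX} for the finer structure at irrational normals.
\item Generically, closed orbits occur for a dense set of classes. For results of this kind see \cite{Mas,Y2}, and \cite{BM} for problems of codimension one. They say nothing about a prescribed class, and by KAM theory the remaining classes can have positive measure.
\item For mechanical Hamiltonians, Yu \cite{Y1} recently located all flat edges on the boundary of the minimal level set under an explicit condition at the maximum of the potential.
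\end{itemize}

To our knowledge, the conjecture on $\T^2$ has remained open in the $C^r$ topology for every $r\ge3$. Potentials that close an orbit by a local push live on thin neighborhoods of that orbit, and their higher derivatives are large. Moving $P$ closes orbits at no such cost, but it is not allowed. We show how to obtain the effect of moving $P$ from a potential.

\begin{tcolorbox}[colback=white,colframe=black,boxrule=0.6pt,arc=2mm]
\textbf{Assumption (T).} $H\in C^\infty(\R^2\times\T^2)$, the matrix $H_{pp}$ is everywhere positive definite, and $H(p,x)/|p|\to\infty$ as $|p|\to\infty$, uniformly in $x$.
\end{tcolorbox}

\begin{defin}
A \emph{closed orbit} is an equilibrium or a periodic orbit of the Hamiltonian flow. A periodic orbit is called hyperbolic if it is hyperbolic in its energy level. We denote by $\mathcal O_P$ the set of $V\in C^\infty(\T^2)$ for which the Aubry set of $H+V$ at $P$ is a single hyperbolic closed orbit.
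\end{defin}

{\bf Main Contribution:} We prove Ma\~n\'e's conjecture on $\T^2$ in the $C^\infty$ topology, for every Hamiltonian satisfying (T) and every class.

\begin{theo}\label{main}
Under {\bf Assumption (T)}, for every $P\in\R^2$ the set $\mathcal O_P$ is open and dense in $C^\infty(\T^2)$.
\end{theo}

The second theorem is the geometric form of the first.

\begin{theo}\label{main2}
Under {\bf Assumption (T)}, fix $P\in\R^2$. For every $V$ in an open and dense subset of $C^\infty(\T^2)$, one of the following holds:

(1) $P$ is an interior point of the minimal level set of $\overline H_V$;

(2) there is $m\in\Z^2\setminus\{0\}$ such that $\overline H_V(P')$ depends only on $m\cdot P'$ for $P'$ near $P$, and $P$ is an interior point of a flat edge of its level curve with normal $m$.
\end{theo}

\begin{rmk}
Both theorems apply to $H=\frac12|p|^2$. By Baire's theorem, a generic $V$ satisfies them at any prescribed countable set of classes. There is no conflict with KAM theory: a Diophantine torus persists, but its class may move with $V$. We make no claim about other manifolds.
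\end{rmk}

{\bf Outline of the Paper.} Section 2 recalls the facts we use, proves a gluing lemma, and compares our strategy with that of \cite{Y1}. Sections 3 and 4 prove Theorems \ref{main} and \ref{main2}. Section 5 solves the linear equation near the Mather set on which Section 3 rests. Section 6 has two examples. The Appendix proves a superposition lemma needed in Section 5.

\section{Preliminary}

Let $L(v,x)$ be the Lagrangian of $H$, and let $\X=H_p\cdot D_x-H_x\cdot D_p$ be the Hamiltonian vector field. For $a,b\in\R^2$ we put $a\wedge b=a^\perp\cdot b$, where $a^\perp=(-a_2,a_1)$. We write $\R\Z^2$ for the union of the rational lines through $0$.

\subsection{Mather set and Aubry set}

See \cite{F,M2} for background. We use four known facts.

\medskip
{\bf (P1)} \cite{M2} We have
\[
\overline H(P)=\max_\mu\int\bigl(H-(p-P)\cdot H_p\bigr)\,d\mu,
\]
where $\mu$ ranges over compactly supported invariant probability measures. The maximizers are the \emph{Mather measures}. Their rotation vectors $\rho(\mu)=\int H_p\,d\mu$ form the subdifferential $\partial\overline H(P)$. The \emph{Mather set} is the closure of the union of their supports. It is compact, and every invariant probability measure on it is a Mather measure.

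\medskip
{\bf (P2)} \cite{Be1,F} There is $u\in C^{1,1}(\T^2)$ with $H(P+Du,x)\le\overline H(P)$. The \emph{Aubry set} is the intersection of the level $\{H=\overline H(P)\}$ with the graphs of $P+Du$ over all $C^1$ subsolutions $u$. It is invariant and contains the Mather set.

\medskip
{\bf (P3)} \cite{Be2} If $\Phi$ is a compactly supported Hamiltonian diffeomorphism and $H\circ\Phi$ satisfies (T), then $H\circ\Phi$ and $H$ have the same effective Hamiltonian. This also follows from (P1), because $\Phi$ conjugates the two flows and changes $(p-P)\cdot dx$ by an exact form.

\medskip
{\bf (P4)} \cite{Ma,CI} (a) If the Mather set of $H+V$ at $P$ contains a closed orbit, then $V$ is a $C^\infty$ limit of elements of $\mathcal O_P$.

(b) If $V\in\mathcal O_P$, then $V'\in\mathcal O_{P'}$ for all $(V',P')$ near $(V,P)$, and the new closed orbit is the continuation of the old one.

\smallskip
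For (a), one subtracts a small potential that vanishes exactly on the projected orbit and is transversally nondegenerate. Part (b) comes from the upper semicontinuity of the Ma\~n\'e set and the local maximality of hyperbolic closed orbits.

\subsection{Gluing calibrated arcs}

Replacing $H$ by $H(P+\cdot,\cdot)$ minus a constant, we normalize
\[
P=0,\qquad \overline H(0)=0.
\]
Fix $u$ as in (P2) and put $b(x)=H_p(Du(x),x)$. Orbits in the Mather set project to integral curves of the Lipschitz field $b$. If the Mather set has no equilibrium, then $b\ne0$ on its projection.

The next lemma is a quantitative version of the fact that flat edges cannot have irrational normals.

\begin{lem}\label{lem:glue}
Suppose that the Mather set contains no closed orbit. Let $\mu$ be a Mather measure with rotation vector $\rho$. Then there are a constant $C$ and a sequence of Lipschitz curves $\gamma:[0,T]\to\R^2$ with $\gamma(T)-\gamma(0)=m\in\Z^2$, along which $\delta=|\rho\wedge m|$ is positive and tends to $0$, such that:

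(1) $1\le T\le C/\delta$;

(2) $\int_0^TL(\dot\gamma,\gamma)\,dt\le C\delta^2$;

(3) for a projected orbit $\xi$ of $\operatorname{supp}\mu$, we have $\gamma=\xi$ on $[0,T-1]$ and $|\gamma-\xi|+|\dot\gamma-\dot\xi|\le C\delta$ on $[T-1,T]$.

In particular, $\rho\notin\R\Z^2$.
\end{lem}

\begin{proof}
View $\mu$ as a measure on $\T^2$. The vector measure $b\mu$ is divergence free, so there is a stream function $F$ on $\R^2$ with
\[
DF=(b\mu)^\perp,\qquad F(x+m)-F(x)=\rho\wedge m\quad(m\in\Z^2).
\]
In a flow box of $b$ with transversal coordinate $y$, we have $\mu=\nu(dy)\,dt$, and $F$ is a primitive of $\pm\nu$ in $y$. The measure $\nu$ has no atoms, since an atom would lie on a closed orbit. Hence $F$ is continuous, and it is constant along the orbits in the support.

Fix a transversal segment $\sigma$ with $\nu(\sigma)>0$. Consider the open intervals $I\subset\sigma$ with $|I|>A\nu(I)$. Any compact subset of their union has a subcover of multiplicity at most two, so the union has $\nu$-measure at most $2|\sigma|/A$. For large $A$, its complement $\mathcal G$ has positive measure. By continuity, $|I|\le A\nu(I)$ for every interval $I\subset\sigma$ with an endpoint in $\mathcal G$.

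By Birkhoff's theorem, some orbit in the support meets $\mathcal G$ at least $k+1$ times during $[0,Ck]$, for all large $k$. These points are distinct. Two of them bound an interval $I$ with $0<\nu(I)\le\nu(\sigma)/k$. Let $\xi:[0,T]\to\R^2$ be a lift of the arc between them. Write
\[
\xi(0)+m=\xi(T)+e,\qquad m\in\Z^2,\quad |e|=|I|.
\]
Since $F(\xi(T))=F(\xi(0))$, we get $\delta=|\rho\wedge m|=\nu(I)$. Therefore $|e|\le A\delta$ and $T\le Ck\le C'/\delta$. Also $T\to\infty$ as $k\to\infty$, for otherwise the arcs would accumulate on a closed orbit.

Put $\gamma(t)=\xi(t)+(t-T+1)_+\,e$. Then (1) and (3) hold. Along $\xi$ we have $L=Du\cdot\dot\xi$, and the first variation of the action is $Du(\xi(T))\cdot e$. Hence
\[
\int_0^TL(\dot\gamma,\gamma)\,dt\le u(\xi(T))-u(\xi(T)+e)+Du(\xi(T))\cdot e+C|e|^2\le C\delta^2.
\]
Finally, if $\rho\in\R\Z^2$, the numbers $\rho\wedge m$ form a discrete group, which is incompatible with $0<\delta\to0$.
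\end{proof}

\begin{cor}\label{cor:frozen}
Let $\mathcal U\subset C^\infty(\T^2)$ be convex and open. Suppose that for no $V\in\mathcal U$ does the Mather set of $H+V$ at $0$ contain a closed orbit. Then the sets $\partial\overline H_V(0)$, $V\in\mathcal U$, all lie on one open ray. For every vector $\n$ perpendicular to this ray,
\begin{equation}\label{frozen}
\overline H_V(s\n)\ge\overline H_V(0)\qquad\text{for all }s\in\R,\ V\in\mathcal U.
\end{equation}
\end{cor}

\begin{proof}
The convex set $\partial\overline H_V(0)$ avoids $\R\Z^2$, so it lies on an open ray of irrational direction. By \eqref{infmax}, $|\overline H_V-\overline H_{V'}|\le\|V-V'\|_\infty$. Thus the subdifferential is upper semicontinuous in $V$, and the direction is continuous in $V$. Being always irrational, it is constant. Now \eqref{frozen} is the subgradient inequality.
\end{proof}

\subsection{Sketch of the Proof: Comparison with the minimal level set}

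Our plan resembles the scheme of \cite{Y1}, which develops that of Bangert \cite{B}. There the minimizers are read off from the normal to the level curve, and flatness is tested by gluing calibrated pieces. The proof then splits according to whether the minimizers leave a gap. If they fill the plane instead, a computation at a single point shows that the situation is exceptional. We apply this link between normals and flatness to the dependence of the normal on $V$. No theorem of \cite{Y1} is needed.

\medskip
{\bf 1:} If the conjecture fails, an irrational normal is frozen on an open set of potentials, which gives \eqref{frozen}. On the other hand, the glued curves of Lemma \ref{lem:glue} gain an amount of order $|s|^3$ per unit time when the class moves by $s\n$. So it is enough to imitate this move by a potential with error $O(s^4)$.

\medskip
{\bf 2 (Key Step):} The imitation reduces to a linear equation along the Mather set. Matching only first derivatives along a Lipschitz set would produce a rough potential. We match $N$ derivatives instead. This turns the problem into an ordinary differential equation across the orbits, and $N$ integrations give a potential of class $C^N$.

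\medskip
{\bf 3:} That solution has to be cut off. We can do this in a gap, and also wherever the Mather set fails to be smooth. The only remaining case is a smooth foliation of the torus. There the obstruction disappears after changing the third derivatives of $u$ at one point.

\section{Proof of Theorem \ref{main}}

Let $\K$ be a nonempty compact invariant subset of the Mather set. Let $d(x)$ be the distance from $x$ to the projection of $\K$.

\begin{defin}\label{def:flex}
The triple $(H,u,\K)$ is \emph{flexible} if for every $r\ge2$ there is $N=N(r)$ such that each $R\in C^N(\R^2\times\T^2)$ can be written as
\begin{equation}\label{linear}
R=\chi+\X\Psi+MH+E.
\end{equation}
Here $\chi\in C^r(\T^2)$, the functions $\Psi,M\in C^r(\R^2\times\T^2)$ have compact support, and on each bounded set
\[
|E(p,x)|\le C\bigl(|p-Du(x)|^2+d(x)^r\bigr).
\]
\end{defin}

Theorem \ref{theo:flex} below shows that flexibility can be arranged when there are no closed orbits. We first pass from \eqref{linear} to a nonlinear statement by the usual normal form procedure.

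\begin{lem}\label{lem:imitate}
Suppose $(H,u,\K)$ is flexible. Fix $r\ge2$, $\n\in\R^2$ and a bounded set $B\subset\R^2\times\T^2$. For small $s$ there are a smooth potential $V_s$ with $\|V_s\|_{C^r}\le C|s|$ and a smooth compactly supported Hamiltonian diffeomorphism $\Phi_s$ with the following properties. The Hamiltonian $\widehat H_s=(H+V_s)\circ\Phi_s$ satisfies (T) and $|\widehat H_s-H|\le C|s|$. On $B$,
\[
\widehat H_s(p-s\n,x)=\bigl(1+O(s)\bigr)H(p,x)+\mathcal E_s(p,x),
\]
where
\begin{equation}\label{twosided}
-C|s|\bigl(|p-Du|^2+d^2\bigr)-Cs^4\ \le\ \mathcal E_s\ \le\ C|s|\,|p-Du|^2+Cs^4.
\end{equation}
\end{lem}

\begin{proof}
Let $\Phi^\Psi_t$ be the Hamiltonian flow of $-\Psi$, so that $H\circ\Phi_t^\Psi=H+t\X\Psi+O(t^2)$. Start with
\[
V_s=s\chi_1+s^2\chi_2+s^3\chi_3,\qquad \Phi_s=\Phi^{\Psi_1}_{s}\circ\Phi^{\Psi_2}_{s^2}\circ\Phi^{\Psi_3}_{s^3}.
\]
For $j=1,2,3$, the coefficient of $s^j$ in $\widehat H_s(p-s\n,x)$ has the form $\chi_j+\X\Psi_j-R_j$. Here $R_1=\n\cdot H_p$, and $R_j$ is a polynomial in the derivatives of order at most three of $H$ and of $\chi_i,\Psi_i$ with $i<j$.

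Set $r_3=r+5$ and $r_{j-1}=3+\max\{r_j,N(r_j)\}$. We solve \eqref{linear} for $R_1,R_2,R_3$ in turn, with regularities $r_1,r_2,r_3$. Taylor's formula gives, on $B$,
\[
\widehat H_s(p-s\n,x)=\Bigl(1-\sum_js^jM_j\Bigr)H-\sum_js^jE_j+O(s^4),
\]
with $|E_j|\le C(|p-Du|^2+d^{r+1})$.

Next we give a sign to the error in the gaps. A power of the regularized distance \cite[Ch.~VI]{S} provides $\mathfrak d\in C^r(\T^2)$ with $C^{-1}d^{r+1}\le\mathfrak d\le Cd^{r+1}$. Subtract $A|s|\mathfrak d$ from $V_s$. The map $\Phi_s$ moves points by $O(s)$, and for $|x'-x|\le C|s|$ we have
\[
C^{-1}d(x)^{r+1}-C|s|^{r+1}\le\mathfrak d(x')\le Cd(x)^{r+1}+C|s|^{r+1}.
\]
Since $r+2\ge4$, a large fixed $A$ yields \eqref{twosided}.

Finally, mollify $\chi_j,\Psi_j,\mathfrak d$ at a scale depending on $s$. This keeps their norms bounded and changes $\widehat H_s$ by at most $s^4$. The map $\Phi_s$ is $O(s)$-close to the identity in $C^2$ and equals it outside a fixed compact set. Hence $\widehat H_s$ satisfies (T) and $|\widehat H_s-H|\le C|s|$.
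\end{proof}

{\bf Proof of Theorem \ref{main}.} Openness is (P4b). Suppose that $\mathcal O_P$ is not dense. By (P4a), there is a convex open set of potentials whose Mather sets contain no closed orbit. We absorb one of these potentials into $H$ and normalize $P=0$, $\overline H(0)=0$. By Theorem \ref{theo:flex}, after absorbing one more arbitrarily small potential, we may assume that some triple $(H,u,\K)$ is flexible.

Take an invariant probability measure $\mu$ on $\K$. It is a Mather measure. Let $\rho$ be its rotation vector and put $\n=\rho^\perp$. By Corollary \ref{cor:frozen}, there are $r\ge2$ and $\epsilon_0>0$ such that \eqref{frozen} holds for all smooth $V$ with $\|V\|_{C^r}<\epsilon_0$. Apply Lemma \ref{lem:imitate} with this $r$ and $\n$, and with $B$ the unit neighborhood of $\{H\le2\}$. The constants below do not depend on $s$.

\medskip
{\bf Claim 1.} $\overline H_{V_s}(0)\le Cs^4$.

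\medskip
Since $H(Du,x)\le0$, the upper bound in \eqref{twosided} gives $\widehat H_s(Du-s\n,x)\le Cs^4$. By \eqref{infmax} and (P3), $\overline H_{V_s}(-s\n)\le Cs^4$. The claim follows from \eqref{frozen}.

\medskip
{\bf Claim 2.} For small $s$, every curve from Lemma \ref{lem:glue} satisfies
\begin{equation}\label{final}
s\,\n\cdot m\le C\delta^2+Cs^4T.
\end{equation}

By Claim 1, (P3) and \eqref{infmax}, there is $w\in C^1(\T^2)$ with $\widehat H_s(Dw,x)\le Cs^4$. Put $\omega=Dw+s\n$. Its graph lies in $B$, so the lower bound in \eqref{twosided} gives
\begin{equation}\label{omega}
H(\omega,x)\le C|s|\bigl(|\omega-Du|^2+d^2\bigr)+Cs^4.
\end{equation}
Along $\gamma$ let $\bar p=L_v(\dot\gamma,\gamma)$. By uniform convexity on bounded sets, there is $\kappa>0$ with
\[
\omega\cdot\dot\gamma\le L(\dot\gamma,\gamma)+H(\omega,\gamma)-\kappa|\omega-\bar p|^2.
\]
Insert \eqref{omega} and use $|\omega-Du|^2\le2|\omega-\bar p|^2+2|\bar p-Du|^2$. For small $s$ the negative term absorbs $|\omega-\bar p|^2$, which leaves
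\[
\omega\cdot\dot\gamma\le L(\dot\gamma,\gamma)+C\bigl(|\bar p-Du(\gamma)|^2+d(\gamma)^2\bigr)+Cs^4.
\]
The bracket vanishes on $[0,T-1]$ and is at most $C\delta^2$ on $[T-1,T]$. Integrating and using Lemma \ref{lem:glue}(2) proves \eqref{final}.

\medskip
Now $|\n\cdot m|=\delta$ and $T\le C/\delta$. Choose $s=A\,\n\cdot m$, where $A$ is a constant. Then \eqref{final} reads
\[
A\delta^2\le C\delta^2+CA^4\delta^3.
\]
Fixing $A>C$ and letting $\delta\to0$ gives a contradiction. \qed

\section{Proof of Theorem \ref{main2}}

Let $V\in\mathcal O_P$, and let $m\in\Z^2$ be the homology class of the closed orbit, with $m=0$ for an equilibrium. By (P4b), for $P'$ near $P$ the only Mather measure is carried by a closed orbit of the same class. By (P1), $\overline H_V$ is differentiable near $P$, and its gradient is a positive multiple of $m$.

If $m=0$, the convex function $\overline H_V$ is constant near $P$, which is case (1). If $m\ne0$, it is locally a strictly increasing function of $m\cdot P'$, which is case (2). Theorem \ref{main} completes the proof. \qed

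\section{Local behavior near the Mather set}

We keep the normalization $P=0$, $\overline H(0)=0$.

\begin{theo}\label{theo:flex}
Suppose that the Mather set contains no closed orbit, and let $\K$ be a minimal subset of it.

(1) Unless $u$ is smooth and $\K$ is the whole graph of $Du$, the triple $(H,u,\K)$ is flexible.

(2) In the excluded case, there are arbitrarily $C^\infty$-small $V$ and smooth solutions $\tilde u$ of $H(D\tilde u,x)+V=0$ such that $(H+V,\tilde u,\K')$ is flexible for every nonempty compact invariant subset $\K'$ of the Mather set of $H+V$.
\end{theo}

\subsection{Proof of (1): gaps or a rough foliation}

Fix $r$ and put $N=3r+9$. Since $H_p\ne0$ on $\K$, the level $\{H=0\}$ is smooth near $\K$. Let $\Sigma$ be a small neighborhood of $\K$ in this level. For functions on $\Sigma$, write $R_1\equiv R_2$ if their derivatives up to order $r+1$ agree on $\K$.

\medskip
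{\bf Step I: Flow boxes.} Fix a point of $\K$. Choose affine coordinates $(y,t)$ on the torus, centered at its projection, in which the velocity there is $\partial_t$. Let $q$ be the momentum conjugate to $y$. Near our point, $\Sigma$ is a graph $p_t=-h(q,y,t)$ with $h_{qq}>0$, and $h_q=0$ at the center. The orbits, parametrized by $t$, solve Hamilton's equations for $h$.

For the orbit that has the value $\zeta=(y,q)$ at $t=0$, let $f_t(\zeta)$ be its $y$-coordinate at time $t$. Let $g_t(\zeta)>0$ be the reciprocal of the $t$-component of $H_p$ there. In the coordinates $(\zeta,t)$ we have $\X=g_t^{-1}\partial_t$.

The quotient $\partial_qf_t/\partial_yf_t$ has $t$-derivative $h_{qq}>0$ at $t=0$. So, near the center, the differentials $df_t$ for distinct small $t$ are pairwise independent.

The part of $\K$ over $\{t=0\}$ lies on the Lipschitz curve
\[
z(y)=(y,Q(y)),\qquad Q(y)=\partial_yu(y,0).
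\]
Choose $\ell>0$ so small that the following hold for $|y|\le8\ell$ and $|t|\le2\ell$. First, $|f_t-y|\le\ell/2$ on a neighborhood $\Omega$ of the curve. Second, $y\mapsto f_t(z(y))$ is increasing and bi-Lipschitz, and stays so if $Q$ is modified with its Lipschitz constant increased by at most one.

\medskip
{\bf Claim.} After modifying $Q$ away from $\K$, there is a compact interval $J\subset(2\ell,3\ell)$ such that $Q$ is smooth on no open subinterval of $J$.

\medskip
If the projection of $\K$ misses an interval $J\subset(2\ell,3\ell)\times\{0\}$, replace $Q$ on $J$ by its linear interpolant plus a nowhere smooth $1$-Lipschitz function vanishing at the endpoints. Otherwise the arc of $z$ over $(2\ell,3\ell)$ lies in $\K$. If $Q$ were smooth on a subinterval, the flow would show that $\K$ is a smooth surface near one of its points. By minimality it would be a smooth surface everywhere. Being a Lipschitz graph, it would then be a smooth graph over all of $\T^2$, which is the excluded case. This proves the claim.

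\medskip
{\bf Step II: An approximate solution in one box.} Let $R\in C^N(\Sigma)$ be supported over the square $|y|,|t|\le\ell$, and put
\[
G(\zeta)=\int R(\zeta,t)\,g_t(\zeta)\,dt.
\]
This function vanishes for $|y|\ge3\ell/2$. Fix distinct times $t_0,\dots,t_{N+1}\in(-\ell,\ell)$. Lemma \ref{lem:web} gives $\chi_k\in C^N(\R)$, supported in $[-4\ell,4\ell]$ and with $\|\chi_k\|_{C^N}\le C\|R\|_{C^N}$, such that
\[
G^\flat=G-\sum_kg_{t_k}\,\chi_k\circ f_{t_k}
\]
has zero $N$-jet along the curve $z$.

The sum represents potentials concentrated on the lines $t=t_k$. We spread them in $t$, giving less room to higher frequencies. Take a Littlewood--Paley decomposition of $\chi_k$ and multiply it by a cutoff equal to $1$ on $[-4\ell,4\ell]$. This gives $\chi_k=\sum_{j\ge0}\chi_{k,j}$, with supports in $[-5\ell,5\ell]$ and
\[
\|\chi_{k,j}\|_{C^i}\le C2^{j(i-N)}\|R\|_{C^N}\qquad(0\le i\le N+1).
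\]
Let $\theta$ be a smooth function of integral one supported in $(-1,1)$. For small $\epsilon>0$ put $\epsilon_j=\epsilon4^{-j}$ and
\[
\chi(y,t)=\sum_{k,j}\frac1{\epsilon_j}\,\theta\Bigl(\frac{t-t_k}{\epsilon_j}\Bigr)\chi_{k,j}(y).
\]
The $j$-th term has $C^{r+2}$ norm at most $C_\epsilon4^{j(r+3)}2^{j(r+2-N)}\|R\|_{C^N}$. Since $N>3r+8$, we get $\|\chi\|_{C^{r+2}}\le C_\epsilon\|R\|_{C^N}$.

The map $t\mapsto g_t\,\chi_{k,j}\circ f_t$ is Lipschitz into $C^N(\Omega)$, with constant $C2^j\|R\|_{C^N}$. Hence the error
\[
e=\sum_kg_{t_k}\,\chi_k\circ f_{t_k}-\int\chi(f_t,t)\,g_t\,dt
\]
satisfies
\begin{equation}\label{small}
\|e\|_{C^N}\le C\sum_j\epsilon_j2^j\|R\|_{C^N}\le C\epsilon\|R\|_{C^N},
\end{equation}
with $C$ independent of $\epsilon$.

Let $\theta_0(t)=\ell^{-1}\theta(t/\ell)$, and define
\[
R'=\frac{e(\zeta)\theta_0(t)}{g_t(\zeta)},\qquad
\Psi(\zeta,t)=\int_{-2\ell}^t\Bigl[(R-\chi-R')\,g_\tau-G^\flat\theta_0(\tau)\Bigr]d\tau.
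\]
The integral over $[-2\ell,2\ell]$ is zero. So $\Psi$ vanishes near $t=\pm2\ell$, and
\[
\X\Psi=R-\chi-R'-G^\flat\theta_0/g_t.
\]
Both $R'$ and $\Psi$ vanish for $|y|\ge6\ell$. Multiply them by a fixed cutoff in $\zeta$, supported in $\Omega$ and equal to $1$ near $z([-7\ell,7\ell])$, and extend them by zero. Every point of $\K$ in the box, and every point of $\K$ over the supports of $R$ and $\chi$, lies on an orbit through the curve $z$. Therefore
\begin{equation}\label{onestep}
R\equiv\chi+\X\Psi+R',\qquad \|R'\|_{C^N}\le C\epsilon\|R\|_{C^N},
\end{equation}
and $\|\chi\|_{C^{r+2}}+\|\Psi\|_{C^{r+2}}\le C_\epsilon\|R\|_{C^N}$.

\medskip
{\bf Step III: The exact solution.} Cover the projection of $\K$ by the interiors of finitely many squares as above. With a subordinate partition of unity, \eqref{onestep} extends to all $R\in C^N(\Sigma)$. Fix $\epsilon$ so that $C\epsilon\le\frac12$. Apply \eqref{onestep} again to $R'$, and so on. Summing the geometric series gives $\chi,\Psi\in C^{r+2}$ with $R\equiv\chi+\X\Psi$.

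Now let $R$ be defined on the whole phase space. Solve for its restriction to $\Sigma$, and extend $\Psi$ to a compactly supported $C^{r+2}$ function. Put $F=R-\chi-\X\Psi$. If $\Pi$ is a smooth retraction of a neighborhood of $\K$ onto $\Sigma$, then $F=F\circ\Pi+MH$ near $\K$, with $M\in C^r$. After cutting off $M$, the function $E=F-MH$ satisfies $|E|\le C\operatorname{dist}(\cdot,\K)^{r+1}$ on bounded sets. Since $Du$ is Lipschitz,
\[
\operatorname{dist}((p,x),\K)\le|p-Du(x)|+Cd(x).
\]
This proves flexibility. \qed

\subsection{Proof of (2): a smooth foliation}

Here $u$ is smooth, $H(Du,x)=0$, and $b$ has no zeros. With $H_{pp}$ evaluated on the graph of $Du$, put $Z=H_{pp}b^\perp$. Then $b\wedge Z>0$, so there is a smooth $1$-form $\vartheta$ with
\[
\vartheta(Z)=\dv Z,\qquad \vartheta(b)=2\dv b.
\]

{\bf Claim.} If $d\vartheta\not\equiv0$, then \eqref{linear} can be solved with $|E|\le C|p-Du|^2$.

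\medskip
Use the symplectic coordinates $(q,x)$ with $q=p-Du(x)$. In them, $H=b\cdot q+\frac12q\cdot H_{pp}q+O(|q|^3)$. Take $\Psi=w(x)+Y(x)\cdot q$ and $M=M(x)$, cut off for large $q$. Then
\[
\X\Psi+MH=b\cdot Dw+q\cdot\bigl(H_{pp}Dw+[b,Y]+Mb\bigr)+O(|q|^2).
\]
The term of order zero in $q$ is matched by $\chi$, and the component along $b$ of the linear term is matched by $M$. Put $\psi=b\wedge Y$, which is an arbitrary function. Since $b\wedge[b,Y]=b\cdot D\psi-\psi\dv b$, the remaining equation is
\begin{equation}\label{Lambda}
\Lambda(w,\psi):=Z\cdot Dw+b\cdot D\psi-\psi\dv b=b\wedge R_q(0,x).
\end{equation}
The equation $\Lambda^*\phi=0$ says that $\dv(\phi Z)=0$ and $\dv(\phi b)+\phi\dv b=0$, that is, $d\phi=-\phi\,\vartheta$. A nonzero solution vanishes nowhere and forces $\vartheta$ to be closed. So the self-adjoint elliptic operator $\Lambda\Lambda^*$ is injective, and hence invertible. For large $N$, this solves \eqref{Lambda} with any required regularity. The claim is proved.

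\medskip
It remains to arrange $d\vartheta\not\equiv0$. Fix $x_0$, put $\zeta=b(x_0)^\perp$, and take $w_0\in C^\infty(\T^2)$ equal to $\frac16(\zeta\cdot(x-x_0))^3$ near $x_0$. Set
\[
\tilde u=u+\tau w_0,\qquad V=-H(D\tilde u,x).
\]
Then $V\to0$ in $C^\infty$ as $\tau\to0$, and $\overline H_V(0)=0$. We have
\[
d\vartheta(b,Z)=b\cdot D(\dv Z)-2Z\cdot D(\dv b)-\vartheta([b,Z]).
\]
Passing from $u$ to $\tilde u$ does not change the $1$-jets of $b$ and $Z$ at $x_0$. It changes $\partial_i\partial_jb$ by $\tau\zeta_i\zeta_jH_{pp}\zeta$, and $\partial_i\partial_jZ$ by $\tau\zeta_i\zeta_j$ times a fixed vector. Since $\zeta\cdot b(x_0)=0$, the value of $d\vartheta(b,Z)$ at $x_0$ changes by
\[
-2\tau\,(\zeta\cdot H_{pp}\zeta)^2.
\]
So $d\vartheta\not\equiv0$ for all small $\tau\ne0$, and the claim applies to $H+V$ and $\tilde u$. \qed

\section{Examples}

\begin{example}\rm
Both alternatives of Theorem \ref{main2} occur, and genericity is needed. Let $H=\frac12|p|^2$ and $V=h_1(x_1)+h_2(x_2)$, where each $h_i$ has a unique nondegenerate maximum, equal to $0$. Put $L_i=\int_0^1\sqrt{-2h_i}$. If $|P_i|<L_i$ for both $i$, the Aubry set is a hyperbolic equilibrium. If $|P_1|>L_1$ and $|P_2|<L_2$, it is a hyperbolic periodic orbit. If $|P_i|>L_i$ for both $i$, it is an invariant torus, and $V\notin\mathcal O_P$.
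\end{example}

\begin{example}\rm
The perturbation in Theorem \ref{theo:flex}(2) cannot be omitted. Let $H=\frac12|p+a|^2-\frac12|a|^2$ with $a\notin\R\Z^2$. Then $u=0$, $b=a$, and $\K$ is the zero section. The operator $\Lambda$ has constant coefficients and no term of order zero, so its values have mean zero. For $R=a^\perp\cdot p$, the right side of \eqref{Lambda} is $|a|^2$. Hence this triple is not flexible.
\end{example}

\section{Appendix: A superposition lemma}

The differential system in the next proof is the one that governs abelian relations of planar webs; see \cite{He}. Here we integrate it along a rough curve and treat it as a control system.

\begin{lem}\label{lem:web}
Let $N\ge1$, and let $z(y)=(y,Q(y))$, $y\in I$, be a compact Lipschitz arc in an open set $\Omega\subset\R^2$. Let $f_k,g_k\in C^\infty(\Omega)$ for $0\le k\le N+1$. Assume that $g_k>0$, that the $df_k$ are pairwise independent, and that each $f_k\circ z$ is increasing and bi-Lipschitz. Let $y_0<y_1<y_2$ be interior points of $I$, and assume that $Q$ is smooth on no open subinterval of $J=[y_1,y_2]$.

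Suppose that the $N$-jet of $G\in C^N(\Omega)$ vanishes at $z(y)$ for $y\notin(y_0,y_1)$. Then there are $\chi_k\in C^N(\R)$, supported in $f_k(z([y_0,y_2]))$, such that
\[
G-\sum_kg_k\,\chi_k\circ f_k
\]
has zero $N$-jet along $z$. Moreover, $\|\chi_k\|_{C^N}\le C\|G\|_{C^N}$ with $C$ independent of $G$.
\end{lem}

\begin{proof}
An \emph{array of order $i$} is a family $a=(a_{k,l})$ with $0\le k\le N+1$ and $0\le l\le i$. Let $S_i(\zeta)a$ be the list of derivatives of order at most $i$ of $\sum g_k\,\chi_k\circ f_k$ at $\zeta$, computed with $\chi_k^{(l)}(f_k(\zeta))=a_{k,l}$. The top entries $c_k=a_{k,i}$ affect only the derivatives of order $i$, through
\[
T_i\,c=\sum_kc_k\,g_k\,(df_k)^i.
\]
For $i\le N$, the map $T_i$ is onto the symmetric $i$-forms, by Vandermonde's determinant. Hence $\mathcal N_i=\ker S_i$ is a smooth vector bundle. Truncation $a\mapsto a'$ maps $\mathcal N_i$ onto $\mathcal N_{i-1}$, with kernel $\ker T_i$.

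For an array $a$ of order $i+1$ and a vector $e$, let $\nabla_ea$ be the array of order $i$ with entries $a_{k,l+1}\,df_k(e)$. The chain rule gives
\begin{equation}\label{chain}
(\partial_eS_i)\,a'+S_i\,\nabla_ea=0\qquad\text{for }a\in\mathcal N_{i+1}.
\end{equation}
In particular, $\nabla_e$ maps $\ker T_{i+1}$ into $\ker T_i$.

\medskip
{\bf Step I: The differential equation.} Fix a smooth right inverse of $T_N$. Given an array $a'$ of order $N-1$ at $z(y)$, use it to choose top entries so that the derivatives of order $N$ in $S_Na$ equal those of $G$. Add to these entries a \emph{control} $c(y)\in\ker T_N(z(y))$, which is continuous and supported in the interior of $J$. Then
\begin{equation}\label{ode}
\frac{d}{dy}\,a'=\nabla_{\dot z}\,a,\qquad a'(y_0)=0,
\end{equation}
is an inhomogeneous linear system with bounded measurable coefficients. Its solution $a'$ is Lipschitz, and the top entries of $a$ are continuous. Since $f_k\circ z$ is bi-Lipschitz, the formula $\chi_k(f_k(z(y)))=a_{k,0}(y)$ defines $C^N$ functions whose derivatives are the $a_{k,l}$. They vanish for $y\le y_0$.

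The $N$-th derivatives of $G-\sum g_k\,\chi_k\circ f_k$ vanish on the curve. Integrating along the curve from $y_0$, so do all lower derivatives. In particular, $a'(y_2)\in\mathcal N_{N-1}(z(y_2))$. If we can choose the control so that $a'(y_2)=0$, then $a=0$ for $y\ge y_2$ and the supports are as required.

\medskip
{\bf Step II: Claim.} Let $0\le i\le N-1$. Let $\xi$ be a Lipschitz function on $J$, with values in the linear forms on arrays of order $i$. Suppose that
\begin{equation}\label{adjoint}
\dot\xi(a')+\xi(\nabla_{\dot z}a)=0\qquad\text{for a.e. $y$ and all }a\in\mathcal N_{i+1}(z(y)).
\end{equation}
Then $\xi(y)$ vanishes on $\mathcal N_i(z(y))$ for every $y\in J$.

\medskip
Take local smooth sections $a^j$ of $\mathcal N_{i+1}$ whose truncations form a frame of $\mathcal N_i$. Put $\xi^j=\xi\bigl((a^j)'(z)\bigr)$. By \eqref{adjoint},
\[
\dot\xi^j=\xi\bigl(\partial_{\dot z}(a^j)'-\nabla_{\dot z}a^j\bigr).
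\]
By \eqref{chain}, the argument on the right lies in $\mathcal N_i$. So the $\xi^j$ solve a linear system whose coefficients are smooth in $(z,\dot z)$.

Let $c$ be a local smooth section of $\ker T_{i+1}$. The covector $\Theta(e)=\xi(\nabla_ec)$ is a smooth function of $z$ and the $\xi^j$. By \eqref{adjoint}, $\Theta(1,\dot Q)=0$ almost everywhere. Suppose $\Theta\ne0$ at an interior point of $J$. Since $\dot Q$ is bounded, the coefficient of $\dot Q$ is nonzero there. Near that point, $(Q,\xi^j)$ then solves a smooth system of ordinary differential equations, so $Q$ is smooth. This contradicts the hypothesis. Hence
\[
\xi(\nabla_ec)=0\qquad\text{for all $y\in J$, all $e$, and all }c\in\ker T_{i+1}.
\]

Write $\xi_k$ for the top coefficients of $\xi$, and take $e=e_1,e_2$. We find homogeneous polynomials $P_1,P_2$ of degree $i+1$ with
\[
\xi_k\,df_k(e_\nu)=g_k\,P_\nu(df_k)\qquad(\nu=1,2).
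\]
The polynomial $\eta_2P_1(\eta)-\eta_1P_2(\eta)$ has degree $i+2$ and vanishes on $N+2\ge i+3$ lines, so it is zero. Thus $P_\nu=\eta_\nu P_0$, and $\xi_k=g_kP_0(df_k)$. In other words, the top part of $\xi$ equals $\lambda\circ T_i$ for a linear form $\lambda$, which is Lipschitz in $y$.

Subtract from $\xi$ the form obtained by applying $\lambda$ to the derivatives of order $i$ in $S_i$. This does not change $\xi$ on $\mathcal N_i$, and by \eqref{chain} it preserves \eqref{adjoint}. Now the top coefficients of $\xi$ vanish. If $i=0$, we are done. Otherwise \eqref{adjoint} becomes the same condition with $i-1$ in place of $i$, and the claim follows by induction.

\medskip
{\bf Step III: Choice of the control.} Take $G=0$, and consider the linear map $c\mapsto a'(y_2)\in\mathcal N_{N-1}(z(y_2))$. Let $\xi(y_2)$ be a linear form that annihilates its range. Extend it to $J$ by the adjoint of the uncontrolled system \eqref{ode}. Variation of constants gives $\int_J\xi(\nabla_{\dot z}c)\,dy=0$ for every control. So $\xi(\nabla_{\dot z}c)=0$ for a.e.\ $y$ and all $c\in\ker T_N$. Together with the adjoint equation, this is \eqref{adjoint} for $i=N-1$.

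By the claim, $\xi(y_2)$ vanishes on $\mathcal N_{N-1}$. Hence the map is onto. Fix a finite-dimensional space of controls on which it is bijective. For general $G$, choose in this space the control that makes $a'(y_2)=0$. It depends linearly and boundedly on $G$, which gives the estimate.
\end{proof}

\end{document}
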